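\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}

\title[Universality of large amplitude blowup]{Universality of large amplitude blowup for the hyperbolic Yang-Mills equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\geq5$, the Yang-Mills equations on $\R^{1+d}$ have an explicit equivariant self-similar solution, which is conjectured to describe the evolution of generic large equivariant data. So far, this has been established only for data close to that solution. We prove a large data form of the conjecture in all sufficiently high dimensions: any smooth equivariant data whose radial profile is positive at the origin blow up with the conjectured rate and profile once they are multiplied by a large enough constant. The proof rests on a positivity property of the Taylor coefficients of the solutions with spatially constant profiles as data. We also show that for $d\geq10$ all large multiples of arbitrary nonzero smooth equivariant data blow up in at least one time direction.
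\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $A=(A_0,\dots,A_d)$ be an $\mathfrak{so}(d,\R)$-valued 1-form on the Minkowski space $\R^{1+d}$, with curvature $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$. We study the \emph{hyperbolic Yang-Mills equations}
\begin{equation}\label{Eq:YM}
\partial^\mu F_{\mu\nu}+[A^\mu,F_{\mu\nu}]=0
\end{equation}
in the energy-supercritical range $d\geq5$, for \emph{equivariant} connections
\begin{equation}\label{Def:Ansatz}
A(t,x)=u(t,|x|)\,\sigma(x),\qquad \sigma_0=0,\quad \sigma_k^{ij}(x)=\delta^j_kx^i-\delta^i_kx^j .
\end{equation}
For these, \eqref{Eq:YM} is equivalent to a radial wave equation in $d+2$ space dimensions \cite{Dum82},
\begin{equation}\label{Eq:u}
\Big(\partial_t^2-\partial_r^2-\frac{d+1}{r}\partial_r\Big)u=(d-2)u^2(3-r^2u),
\end{equation}
which is invariant under the scaling
\begin{equation}\label{Eq:Scaling}
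u(t,r)\mapsto\la^2u(\la t,\la r),\qquad\la>0.
\end{equation}
We call a function of $r$ \emph{smooth} if it is smooth as a radial function on $\R^{d+2}$. Given smooth data, the \emph{blowup time at the origin} is the supremum of all $T>0$ for which a smooth solution exists on the lightcone
\[
\Gamma_T:=\{(t,r):0\leq t<T,\ 0\leq r\leq T-t\}.
\]

Eq.~\eqref{Eq:u} has the self-similar solution
\begin{equation}\label{Def:uT}
u_T(t,r)=\frac{1}{(T-t)^2}\,\phi\Big(\frac{r}{T-t}\Big),\qquad\phi(\rho)=\frac{\alpha}{\rho^2+\beta},
\end{equation}
where
\begin{equation}\label{Def:AlphaBeta}
\alpha=2\Big(1+\sqrt{\tfrac{d-4}{3(d-2)}}\Big),\qquad\beta=\tfrac13\Big(2d-8+\sqrt{3(d-2)(d-4)}\Big).
\end{equation}
This formula is due to Bizo\'n \cite{Biz02} for $d=5$, and to Biernat and Bizo\'n \cite{BieBiz15} in general. We write $A_T$ for the corresponding connection and $\Phi(x):=\phi(|x|)\sigma(x)$ for its profile.

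The numerical studies \cite{BizTab01,Biz02,BieBiz15} led to the conjecture that generic large equivariant data blow up, and that they do so by converging to $A_T$. The basic experiment, carried out by Bizo\'n and Tabor \cite{BizTab01} for $d=5$, is to fix the shape of the data and raise the amplitude. For large amplitudes one then sees the profile $\phi$, whatever the shape. Glogi\'c \cite{Glo22} took a first step towards the conjecture in higher dimensions by proving that $A_T$ is stable for all odd $d\geq5$. That result and its later extensions start from data close to those of $A_T$, so they do not explain why other solutions come near $A_T$ at all. Our main result shows that in high dimensions they do. Its only assumption on the shape of the data is a sign at one point.

\begin{theorem}\label{Thm:Main}
Let $d\geq1000$ and let $k>\frac d2+1$ be an integer. There exist $\omega,T_0,T_1>0$ with the following property. Let $f,g:[0,\infty)\to\R$ be smooth, and consider one of the families of initial data
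\begin{itemize}
\item[(a)] $(u,\partial_tu)|_{t=0}=(af,ag)$, where $f(0)>0$;
\item[(b)] $(u,\partial_tu)|_{t=0}=(f,ag)$, where $g(0)>0$.
\end{itemize}
Then for every sufficiently large $a>0$ the solution of \eqref{Eq:u} blows up at the origin at a finite time $T=T(a)$, and the following hold.
\begin{itemize}
\item[(1)] As $a\to\infty$ we have $(af(0))^{1/2}\,T(a)\to T_0$ in case \emph{(a)}, and $(ag(0))^{1/3}\,T(a)\to T_1$ in case \emph{(b)}.
\item[(2)] The connection \eqref{Def:Ansatz} satisfies
\begin{equation}\label{Eq:MainEst}
\big\|(T-t)A\big(t,(T-t)\,\cdot\,\big)-\Phi\big\|_{H^k(\B^d)}\lesssim(T-t)^\omega
\end{equation}
for all $t\in[0,T)$, with an implicit constant that depends on the data.
\end{itemize}
\end{theorem}

Our second result concerns the occurrence of blowup alone. It needs no sign condition, and it holds from dimension ten on.

\begin{theorem}\label{Thm:Blowup}
Let $d\geq10$. There is a constant $C_d$ such that every smooth solution of \eqref{Eq:u} on a double cone $\{|t|+r<R\}$ satisfies $r^2u<1$ there, and
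\begin{equation}\label{Eq:Apriori}
r^2|u(t,r)|+r^3|\partial_tu(t,r)|\leq C_d\quad\text{for}\quad|t|+r\leq\tfrac R2 .
\end{equation}
Consequently, if $(f,g)$ is smooth and not identically zero, then for all sufficiently large $|a|$ the solution with data $(af,ag)$ blows up at the origin in finite positive or negative time. If $g=0$, it blows up in both time directions.
\end{theorem}

\begin{remark}
Case (a) contains the Gaussian family $f(r)=e^{-c(r-r_0)^2}$, $g=0$, used in \cite{BizTab01}. The data in Theorem \ref{Thm:Main} are not close to those of any $u_T$. For instance, the scale invariant quantity $(\partial_tu)^2/u^3$ at the origin equals $4\beta/\alpha$ for $u_T$, while it vanishes for time-symmetric data. The proof also shows that \eqref{Eq:MainEst} persists under small equivariant perturbations of the data.
\end{remark}

\begin{remark}
Theorem \ref{Thm:Main} does not settle the whole conjecture. We do not determine the profile when $f(0)<0$ in case (a), nor for blowup at moderate amplitudes. In case (b), time reversal shows that $g(0)<0$ leads to the same blowup backward in time. The number $1000$ is not optimized, but our argument does need $d$ to be large; see Sec.~\ref{Sec:Overview}.
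\end{remark}

\subsection{History of the problem and related results}
Smooth Yang-Mills fields are global for $d=3$, by Eardley and Moncrief \cite{EarMon82}. For $d=4$, blowup was constructed by Krieger, Schlag and Tataru \cite{KriSchTat09} and by Rapha\"el and Rodnianski \cite{RapRod12}, and a large data theory is due to Oh and Tataru \cite{OhTat21}.

For $d\geq5$ the energy does not control any scale invariant norm, and most work has focused on special solutions. The first self-similar ones were constructed by Cazenave, Shatah and Tahvildar-Zadeh \cite{CazShaTah98}. Stability of $u_T$ in the backward lightcone was proved for $d=5$ by Donninger \cite{Don14} and by Costin, Donninger, Glogi\'c and Huang \cite{CosDonGloHua16}, and for all odd $d$ in \cite{Glo22}. The last paper also solves the underlying spectral problem for every $d\geq5$. Stability is now known in all supercritical dimensions, globally in space by Glogi\'c \cite{Glo23}, and in regions reaching past the blowup time by Donninger and Ostermann \cite{DonOst21,DonOst24}. These are the results closest to ours, and we use \cite{DonOst24} in the last step of the proof. For the related wave maps problem, Donninger and Moscatelli \cite{DonMos26} have proved stability without symmetry.

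In high dimensions $\phi$ has competitors. Bizo\'n, Glogi\'c and Wasserman \cite{BizGloWas26} found a second explicit smooth profile, and a third profile exists as well \cite{BizGloWas26,BizKlu26,Biz26}. Theorem \ref{Thm:Main} therefore has to show both that the blowup is self-similar and that it selects $\phi$. For the one-dimensional wave equation with a power nonlinearity, Merle and Zaag \cite{MerZaa07} obtained a universality theorem by means of a Lyapunov functional. We know of no usable functional of this kind for \eqref{Eq:u}. We are also not aware of an earlier result for \eqref{Eq:u} that identifies the profile for data not assumed to lie near a given blowup solution.

\subsection{Overview of the paper and sketch of the proofs}\label{Sec:Overview}
Theorem \ref{Thm:Blowup} is proved in Sec.~\ref{Sec:Apriori}. We use the familiar device of treating $r$ as the evolution variable. For $d\geq10$ this evolution keeps $1-r^2u$ positive, and the test function method (see, e.g., \cite{MitPoh01}) then gives an upper bound. The same threshold $d=10$ appears for the Yang-Mills heat flow in \cite{BizWas15}.

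The proof of Theorem \ref{Thm:Main} is independent of this. After the rescaling \eqref{Eq:Scaling}, the data in that theorem converge locally to constants as $a\to\infty$. Since $A_T$ is stable, it is enough to show that solutions with nonnegative constant data converge to $u_T$. This is the core of the paper, and it occupies Sec.~\ref{Sec:Constant}. Because of the factor $r^2$ in \eqref{Eq:u}, these solutions do not stay constant in space, so the problem does not reduce to an ODE.

We write $u=\alpha U(y,s)$ with $y=\sqrt\beta\,t$ and $s=-r^2$, and expand $U$ in powers of $y$ and $s$. The solution $u_T$ becomes $((y_*-y)^2-s)^{-1}$, with $y_*=\sqrt\beta\,T$. It has positive coefficients and satisfies $U_s=U^2$. We therefore measure the deviation from $u_T$ by
\[
J:=U^2-U_s,
\]
somewhat in the spirit of the auxiliary functions of Friedman and McLeod \cite{FriMcL85} for parabolic blowup. In place of a maximum principle, we prove that \emph{all Taylor coefficients of $U$ and $J$ are nonnegative}.

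The obstacle is that the Laplacian enters the recursion for the coefficients with a negative sign. A lower bound for $J$ thus requires an upper bound for $J_s$, which in turn requires a lower bound for $J_{ss}$. We show that the trivial lower bound for $J_{ss}$ suffices at this point, so that an induction on the order in $y$ closes. The dimension enters through the parameter $\nu=2(d+2)/\beta$. The decisive inequality needs, up to small errors, $\nu<\frac{18}{11}=1.636\ldots$, and $\nu\to12-6\sqrt3=1.607\ldots$ as $d\to\infty$.

Positivity gives scale invariant bounds for $U$ on a complex neighborhood of the lightcone. An ODE argument on the axis shows that $J/U^2\to0$ there, and analyticity then identifies the blowup limit. In Sec.~\ref{Sec:Large} we pass from constant data to data of large amplitude.

\subsection{Notation and conventions}
We write $\B^n_R$ for the open ball of radius $R$ about the origin in $\R^n$, and $\B^n:=\B^n_1$. The notation $a\lesssim b$ means $a\leq Cb$ for a constant $C>0$. Subscripts $t,r,y,s$ denote derivatives.

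We work with formal power series in $y$ whose coefficients are real polynomials in $s$. The coefficient of $y^m$ in $X$ is denoted by $[X]_m$. For series or polynomials, $X\succeq Z$ (or $Z\preceq X$) means that all coefficients of $X-Z$ are nonnegative. Such an inequality holds \emph{at order $m$} if $[X]_m\succeq[Z]_m$, and \emph{up to order $m$} if it holds at the orders $0,\dots,m$. Inequalities up to order $m$ can be added, differentiated in $s$, and multiplied by series that are nonnegative up to order $m$. Differentiation in $y$ loses one order, and the integration $\int X:=\int_0^yX\,dy'$ gains one.

\section{A priori bounds and blowup in lightcones}\label{Sec:Apriori}
\noindent Let $d\geq10$, and let $u$ be a smooth solution of \eqref{Eq:u} on $D:=\{|t|+r<R\}$. We set
\[
w:=1-r^2u,\qquad p:=\tfrac{d-3}{2},\qquad v:=r^pw .
\]
Then $w_{tt}-w_{rr}-\frac{d-3}{r}w_r=\frac{d-2}{r^2}w(1-w^2)$, and hence
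\begin{equation}\label{Eq:v}
v_{rr}-v_{tt}=h:=r^{p-2}\big(\mu w+(d-2)w^3\big),\qquad\mu:=p(p-1)-(d-2).
\end{equation}
Here $\mu=\frac14(d^2-12d+23)>0$, since $d\geq10$. As $p\geq\frac72$, the function $v$ is $C^2$ up to the axis, where $v=v_r=0$. D'Alembert's formula in the variable $r$ gives
\begin{equation}\label{Eq:dAlembert}
v(t,r)=\frac12\iint_{\Delta(t,r)}h,\qquad\Delta(t,r):=\{(t',r'):0<r'<r-|t-t'|\}.
\end{equation}
Note that $|t'|+r'\leq|t|+r$ on $\Delta(t,r)$.

\begin{proof}[Proof of Theorem \ref{Thm:Blowup}]
Suppose that $w\leq0$ somewhere in $\{|t|+r\leq R'\}$, with $R'<R$. Choose such a point $(t,r)$ with minimal $r$. Then $r>0$, and $w>0$ on $\Delta(t,r)$. By \eqref{Eq:dAlembert} we get $v(t,r)>0$, a contradiction. Thus $w>0$ on $D$, that is, $r^2u<1$.

Now let $|t_*|+r_*\leq R/2$ with $r_*>0$. The square $S:=\{|t-t_*|\leq r_*/4,\ |r-r_*|\leq r_*/4\}$ lies in $D$. Let $S'$ be the concentric square of half the size, and let $0\leq\zeta\leq1$ be a standard cutoff on scale $r_*$, supported in $S$ and equal to $1$ on $S'$. We test \eqref{Eq:v} with $\zeta^6$. Since $w>0$, integration by parts and H\"older's inequality yield
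\[
\iint w^3\zeta^6\lesssim\iint w\zeta^4\lesssim r_*^{4/3}\Big(\iint w^3\zeta^6\Big)^{1/3}.
\]
Here and below, the constants depend only on $d$. Therefore $\iint_{S'}w^3\lesssim r_*^2$, and as $w\leq1+w^3$ we get $\iint_{S'}h\lesssim r_*^p$.

Let $|t|+r\leq R/2$. The part of $\Delta(t,r)$ on which $2^{-n-1}r<r'\leq2^{-n}r$ is covered by $O(2^n)$ squares $S'$ with centers in that part. Hence
\[
v(t,r)\lesssim\sum_{n\geq0}2^n(2^{-n}r)^p\lesssim r^p .
\]
So $0<w\lesssim1$ and $0\leq h\lesssim r^{p-2}$ for $|t|+r\leq R/2$. Differentiating \eqref{Eq:dAlembert}, we find
\[
|v_t(t,r)|=\frac12\Big|\int_0^r\big(h(t+r-r',r')-h(t-r+r',r')\big)dr'\Big|\lesssim r^{p-1}.
\]
Since $v_t=-r^{p+2}u_t$, this proves \eqref{Eq:Apriori}.

Finally, choose $r_0>0$ with $(f(r_0),g(r_0))\neq(0,0)$. For large $|a|$ the data $(af,ag)$ violate \eqref{Eq:Apriori} at $(0,r_0)$, so there is no smooth solution on $\{|t|+r<2r_0\}$. Thus the forward or the backward blowup time at the origin is at most $2r_0$. If $g=0$, the solution is even in $t$ and the two times agree.
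\end{proof}

\section{The evolution of constant data}\label{Sec:Constant}
\noindent From now on $d\geq1000$. The aim of this section is the following result.

\begin{proposition}\label{Prop:Constant}
Let $\gamma_0,\gamma_1\geq0$ be constants, not both zero. There exist $T_*>0$ and a smooth solution $u$ of \eqref{Eq:u} on $\{0\leq t<T_*,\ r\leq3(T_*-t)\}$ with data $(\gamma_0,\gamma_1)$ such that, with $\tau=T_*-t$,
\begin{equation}\label{Eq:ConvConst}
\big(\tau^2u(t,\tau\rho),\ \tau^3u_t(t,\tau\rho)\big)\longrightarrow\Big(\frac{\alpha}{\rho^2+\beta},\ \frac{2\alpha\beta}{(\rho^2+\beta)^2}\Big)
\end{equation}
in $C^\infty(\overline{\B^{d+2}_2})^2$ as $t\to T_*^-$.
\end{proposition}

\noindent The limit in \eqref{Eq:ConvConst} is the pair of initial data of $u_T$ for $T=1$.

\subsection{Change of variables}
We write
\begin{equation}\label{Def:U}
u(t,r)=\alpha U(y,s),\qquad y=\sqrt\beta\,t,\qquad s=-r^2,
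\end{equation}
and set $\e:=1/\beta$ and $\nu:=2(d+2)/\beta$. From \eqref{Def:AlphaBeta} we have $3(d-2)\alpha=6\beta+2(d+2)$ and $(d-2)\alpha^2=8(\beta+1)$. Eq.~\eqref{Eq:u} therefore becomes
\begin{equation}\label{Eq:U}
U_{yy}+\nu U_s+4\e sU_{ss}=(6+\nu)U^2+8(1+\e)sU^3 .
\end{equation}
Since $\frac{2+\sqrt3}{3}(d-4)\leq\beta\leq\frac{2+\sqrt3}{3}d$ and $d\geq1000$, we have
\begin{equation}\label{Eq:Param}
0<\e\leq10^{-3},\qquad1.6\leq\nu\leq1.62 .
\end{equation}
This is all we use about the dimension. The initial conditions are
\begin{equation}\label{Eq:Data}
U(0,s)=c_0:=\gamma_0/\alpha,\qquad U_y(0,s)=c_1:=\gamma_1/(\alpha\sqrt\beta).
\end{equation}
Eq.~\eqref{Eq:U} expresses $[U]_{m+2}$ through $[U]_0,\dots,[U]_m$. Hence \eqref{Eq:U} and \eqref{Eq:Data} determine a unique formal series $U$, and each $[U]_m$ is a polynomial in $s$.

\subsection{Algebraic identities}
The two basic quantities, both of which vanish for the self-similar solution, are
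\[
J:=U^2-U_s,\qquad E:=U_y^2-4U^3-4sU^4 .
\]
We also define
\begin{gather*}
P:=6U^2+8sU^3,\qquad Q:=12U+24sU^2,\\
M:=\nu J+8\e sUJ+4\e sJ_s,\qquad B:=2UM-M_s,\qquad G:=2E+B,\\
W:=U_yJ_y-PJ,\qquad Y:=2U_yJ-UJ_y,\qquad I:=4UJ-J_s .
\end{gather*}
Using $U_s=U^2-J$, we can write $B$ as
\begin{equation}\label{Eq:B}
B=\nu(2UJ-J_s)+\e\big(8s(U^2+J)J-8UJ-4J_s-4sJ_{ss}\big).
\end{equation}

\begin{lemma}\label{Lem:Identities}
The following identities hold:
\begin{gather}
U_{yy}=P+M,\qquad E_y=2U_yM,\qquad E_s=4UE-2W,\label{Id:U}\\
J_{yy}=QJ+G,\qquad W_y=MJ_y+U_yG,\label{Id:J}\\
Y_{yy}=(6U^2J+2MJ)_y+MJ_y-UG_y,\label{Id:Y}\\
I_{yy}=QI+12W+6PJ+4MJ+(12+48sU)J^2+4UB-B_s .\label{Id:I}
\end{gather}
\end{lemma}

\begin{proof}
From $U_s=U^2-J$ we get $U_{ss}=2U^3-2UJ-J_s$ and $U_{ys}=2UU_y-J_y$, as well as
\[
P_y=QU_y,\qquad P_s=20U^3+24sU^4-QJ,\qquad Q_s=6P-(12+48sU)J .
\]
Inserting the expressions for $U_s$ and $U_{ss}$ into \eqref{Eq:U} gives $U_{yy}=P+M$. Hence $E_y=2U_y(U_{yy}-P)=2U_yM$. Moreover,
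\[
E_s=2U_y(2UU_y-J_y)-2P(U^2-J)-4U^4=4UE-2W .
\]
Next,
\[
J_{yy}=2U_y^2+2UU_{yy}-(U_{yy})_s=2(E+4U^3+4sU^4)+2UP-P_s+B=QJ+G,
\]
and therefore $W_y=(U_{yy}-P)J_y+U_y(J_{yy}-QJ)=MJ_y+U_yG$. Since $3P-UQ=6U^2$, we have
\[
Y_y=2U_{yy}J+U_yJ_y-UJ_{yy}=6U^2J+2MJ+W-UG,
\]
and one more differentiation gives \eqref{Id:Y}. Finally, \eqref{Id:I} follows from
\begin{align*}
(UJ)_{yy}&=UQJ+3PJ+MJ+2W+2UE+UB,\\
(J_{yy})_s&=QJ_s+6PJ-(12+48sU)J^2+8UE-4W+B_s .\qedhere
\end{align*}
\end{proof}

\subsection{Positivity of the Taylor coefficients}
The next proposition is the central step of the proof.

\begin{proposition}\label{Prop:Positivity}
Assume \eqref{Eq:Param}, and let $c_0,c_1\geq0$. Then
\begin{equation}\label{Eq:Pos}
U\succeq0,\qquad J\succeq\tfrac34c_0U,\qquad J_s\preceq4UJ,\qquad J_{ss}\preceq200\,U^2J,
\end{equation}
and
\begin{equation}\label{Eq:Wronsk}
UJ_y\preceq(2+sU)U_yJ .
\end{equation}
\end{proposition}

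\begin{proof}
We have $U=c_0+c_1y+O(y^2)$ and $J=c_0^2+2c_0c_1y+O(y^2)$, so \eqref{Eq:Pos} holds up to order $1$. We also record that
\begin{equation}\label{Eq:Order2}
\begin{split}
[U_{yy}]_0&=(6+\nu)c_0^2+8(1+\e)c_0^3s,\\
[J_{yy}]_0&=(4+2\nu-8\e)c_0^3+2c_1^2+16(1+\e)c_0^4s .
\end{split}
\end{equation}
Let $m\geq0$, and assume \eqref{Eq:Pos} up to order $m+1$. We prove \eqref{Eq:Pos} at order $m+2$ by comparing second $y$-derivatives at order $m$. Along the way we obtain \eqref{Eq:Wronsk} up to order $m$.

We begin with some consequences of the hypothesis, all valid up to order $m+1$. The series $U$ and $J$, and hence their $s$-derivatives, are nonnegative. Since $U_s+J=U^2$ and $[J_s]_0=0$, we have
\begin{equation}\label{Eq:Basic}
U\succeq c_0,\quad c_0^2\preceq J\preceq U^2,\quad U_s\preceq U^2,\quad U_{ss}\preceq2U^3,\quad J_s\preceq4(UJ-c_0^3).
\end{equation}
From the definition of $M$ and from \eqref{Eq:B} it follows that
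\begin{gather}
\nu J\preceq M\preceq\nu J+24\e sUJ,\label{Eq:M}\\
B\preceq2\nu UJ+8\e s(U^2+J)J,\label{Eq:Bup}\\
B\succeq-2\nu UJ+4\nu c_0^3-\e(24UJ+800sU^2J).\label{Eq:Blow}
\end{gather}
By \eqref{Id:U},
\begin{equation}\label{Eq:Eplus}
E=E^+-4c_0^3-4c_0^4s,\qquad E^+:=c_1^2+2\int U_yM\succeq2\nu\int U_yJ\succeq0 .
\end{equation}
Unless stated otherwise, the inequalities below are meant up to order $m$. In this range $U_y$ and $J_y$ are nonnegative as well.

\medskip
\noindent\emph{Step 1: the first two inequalities in \eqref{Eq:Pos}.}
We have $U_{yy}=P+M\succeq P\succeq0$, which gives the first one. For the second one we need $J_{yy}\succeq\frac34c_0U_{yy}$ at order $m$. For $m=0$ this follows from \eqref{Eq:Order2} and \eqref{Eq:Param}. For $m\geq1$ we have $[E]_m\succeq0$, so \eqref{Id:J} and \eqref{Eq:Blow} give, at order $m$,
\[
J_{yy}\succeq(12-2\nu-24\e)UJ+(24-800\e)sU^2J\succeq8UJ+23sU^2J .
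\]
On the other hand, $\frac34c_0U\preceq J$ and $c_0M\preceq UM$ imply
\[
\tfrac34c_0U_{yy}\preceq(6+\tfrac34\nu)UJ+(8+18\e)sU^2J\preceq8UJ+23sU^2J .
\]

\medskip
\noindent\emph{Step 2: the bound on $J_{ss}$.}
Let $V:=Q+2\nu U=(12+2\nu)U+24sU^2$. By \eqref{Id:J} and \eqref{Eq:Bup},
\begin{equation}\label{Eq:Jup}
J_{yy}\preceq VJ+2E+8\e s(U^2+J)J .
\end{equation}
We differentiate this inequality twice in $s$. The Leibniz rule and \eqref{Eq:Basic} give
\begin{align*}
(UJ)_{ss}&\preceq UJ_{ss}+10U^3J,\\
(sU^2J)_{ss}&\preceq sU^2J_{ss}+12U^3J+22sU^4J,\\
(sJ^2)_{ss}&\preceq2sU^2J_{ss}+16U^3J+32sU^4J,\\
(PJ)_s&\preceq44U^3J+56sU^4J .
\end{align*}
By \eqref{Id:U} we have $E_s=4UE-2U_yJ_y+2PJ\preceq4UE^++2PJ$, and thus
\[
E_{ss}\preceq4U_sE+4UE_s+2(PJ)_s\preceq20U^2E^++136U^3J+176sU^4J .
\]
Adding up, and using $J_{ss}\preceq200U^2J$ and \eqref{Eq:Param}, we get
\begin{equation}\label{Eq:Jss}
(J_{ss})_{yy}\preceq200VU^2J+40U^2E^++720U^3J+900sU^4J .
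\end{equation}
In the other direction, \eqref{Eq:Blow} and \eqref{Eq:Eplus}, together with $c_0^3\preceq UJ$ and $c_0^4\preceq U^2J$, yield
\begin{align*}
J_{yy}&\succeq VJ+2E^+-4\nu UJ-(8-4\nu)c_0^3-8c_0^4s-\e(24UJ+800sU^2J)\\
&\succeq VJ+2E^+-8.1\,UJ-9sU^2J .
\end{align*}
Consequently,
\[
(U^2J)_{yy}\succeq U^2J_{yy}+2UPJ\succeq VU^2J+2U^2E^++3.9\,U^3J+7sU^4J .
\]
Comparison with \eqref{Eq:Jss} shows that $(J_{ss})_{yy}\preceq200(U^2J)_{yy}$.

\medskip
\noindent\emph{Step 3: the inequality \eqref{Eq:Wronsk}.}
We have to show that $Y+sUU_yJ\succeq0$ up to order $m$. By \eqref{Eq:Order2}, $[Y]_0=0$ and $[Y]_1=8(1+\e)c_0^4$. It therefore suffices to consider the second $y$-derivative up to order $m-2$. In this range $U_{yyy}$ and $J_{yy}$ are nonnegative by the hypothesis. From $G_y=4U_yM+B_y$, \eqref{Eq:M}, \eqref{Eq:Bup} and $J\preceq U^2$ we get
\[
UG_y\preceq6\nu UU_yJ+2\nu U^2J_y+\e s(112U^2U_yJ+24U^3J_y).
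\]
Since $\nu<2$, the first two terms on the right are dominated by $(6U^2J)_y$. So \eqref{Id:Y} gives
\[
Y_{yy}\succeq-\e s(112U^2U_yJ+24U^3J_y).
\]
On the other hand,
\[
(UU_yJ)_{yy}\succeq3U_yU_{yy}J+2UU_{yy}J_y\succeq18U^2U_yJ+12U^3J_y .
\]
Hence $(Y+sUU_yJ)_{yy}\succeq0$ up to order $m-2$, as required.

\medskip
\noindent\emph{Step 4: the bound on $J_s$.}
It remains to prove that $[I_{yy}]_m\succeq0$. For $m=0$ this follows from \eqref{Eq:Order2}, because
\[
[(J_s)_{yy}]_0=16(1+\e)c_0^4\quad\text{and}\quad4[(UJ)_{yy}]_0\succeq4[U_{yy}J]_0\succeq24c_0^4 .
\]
Let $m\geq1$. We first bound $W$ from below. By Step 3,
\[
(UJ)_y\preceq3U_yJ+sUU_yJ\preceq3U_yJ+\tfrac12(sU^2J)_y,
\]
so \eqref{Eq:Eplus} implies
\[
E^+\succeq\tfrac{2\nu}3(UJ-c_0^3)-\tfrac\nu3sU^2J .
\]
We combine this with \eqref{Eq:Blow}. Since $\frac{2\nu}3+800\e\leq2$ and $8-\frac{8\nu}3\leq\frac{15}4$, we obtain
\[
G\succeq-\big(\tfrac{2\nu}3+24\e\big)UJ-2sU^2J-\tfrac{15}4c_0^3-8c_0^4s .
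\]
Now $W_y\succeq\nu JJ_y+U_yG$ by \eqref{Id:J}, while $UU_yJ\preceq\frac12(U^2J)_y$ and $U^2U_yJ\preceq\frac13(U^3J)_y$. We integrate in $y$. As $m\geq1$, the constants of integration play no role, and at order $m$ we get
\begin{equation}\label{Eq:W}
12W\succeq6\nu J^2-(4\nu+144\e)U^2J-8sU^3J-45c_0^3U-96c_0^4sU .
\end{equation}

Next we estimate $4UB-B_s$ by means of \eqref{Eq:B}. For the main part we have
\[
(4U-\partial_s)(2UJ-J_s)=6U^2J+2J^2-6UJ_s+J_{ss}\succeq-18U^2J+2J^2 .
\]
The operator $4U-\partial_s$, applied to the coefficient of $\e$ in \eqref{Eq:B}, gives at least
\[
-4U(24UJ+800sU^2J)-8\big(s(U^2+J)J\big)_s\succeq-112U^2J-3312sU^3J .
\]
We insert these two bounds and \eqref{Eq:W} into \eqref{Id:I}, and use $QI\succeq0$ and $MJ\succeq\nu J^2$. At order $m$ this yields
\begin{equation}\label{Eq:Final}
\begin{split}
I_{yy}\succeq{}&(36-22\nu-256\e)U^2J+(40-3312\e)sU^3J\\
&+\big((12+12\nu)J^2-45c_0^3U\big)+48s\big(UJ^2-2c_0^4U\big).
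\end{split}
\end{equation}
By \eqref{Eq:Param}, $36-22\nu-256\e\geq0.104$ and $40-3312\e>0$. Furthermore, $m\geq1$ and $J\succeq\frac34c_0U$ imply
\[
[J^2]_m\succeq2c_0^2[J]_m\succeq\tfrac32c_0^3[U]_m,\qquad[UJ^2]_m\succeq c_0^4[U]_m+2c_0^3[J]_m\succeq\tfrac52c_0^4[U]_m .
\]
Since $\frac32(12+12\nu)\geq46.8$, all four terms on the right of \eqref{Eq:Final} are nonnegative at order $m$. This completes the induction.
\end{proof}

\subsection{Convergence to the self-similar profile}
We now turn the formal series into a solution. Recall that $(c_0,c_1)\neq(0,0)$. Let $b(y):=U(y,0)$, and let $y_*$ be the radius of convergence of this series.

\begin{lemma}\label{Lem:Domain}
We have $0<y_*<\infty$, $b(y)\to\infty$ as $y\to y_*^-$, and
\begin{equation}\label{Eq:TypeI}
b(y)\leq3(y_*-y)^{-2}\quad\text{for}\quad0\leq y<y_* .
\end{equation}
The series $U$ converges absolutely on $\{(y,s)\in\C^2:|y|<y_*,\ |s|\,b(|y|)<1\}$ to a holomorphic solution of \eqref{Eq:U}, and there
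\begin{equation}\label{Eq:Majorant}
|U(y,s)|\leq\frac{b(|y|)}{1-|s|\,b(|y|)} .
\end{equation}
\end{lemma}

\begin{proof}
Setting $s=0$ in \eqref{Id:U} gives
\begin{equation}\label{Eq:b}
b''=6b^2+\nu J(y,0).
\end{equation}
Since $0\preceq J\preceq U^2$, we have $6b^2\preceq b''\preceq(6+\nu)b^2$. Thus $b$ is majorized by the Taylor series of the solution of $z''=(6+\nu)z^2$ with the same data, and $y_*>0$.

On $(0,y_*)$ both $b$ and $b'$ are positive. For $0<y_1<y<y_*$ we have $b'(y)^2\geq4(b(y)^3-b(y_1)^3)$, and therefore
\[
(y-y_1)\,b(y_1)^{1/2}\leq\int_1^\infty\frac{dz}{2\sqrt{z^3-1}}\leq\int_1^\infty\frac{dz}{2z\sqrt{z-1}}=\frac\pi2 .
\]
This proves $y_*<\infty$ and \eqref{Eq:TypeI}.

Suppose that $b$ is bounded on $[0,y_*)$. Then so is $b'$. The functions $b$ and $(6+\nu)b^2-b''$ have nonnegative Taylor coefficients at every $y_1\in[0,y_*)$. The majorization above then shows that the Taylor series of $b$ at $y_1$ has radius of convergence at least some $\delta>0$ independent of $y_1$. All terms are nonnegative, so by rearrangement the series at $0$ converges for $0\leq y<y_1+\delta$. This is impossible for $y_1$ near $y_*$. Hence the increasing function $b$ tends to infinity.

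Finally, write $U=\sum_nb_n(y)s^n$. The inequality $U_s\preceq U^2$ says that $(n+1)b_{n+1}\preceq\sum_{i=0}^nb_ib_{n-i}$. By induction $0\preceq b_n\preceq b^{n+1}$, and the remaining claims follow.
\end{proof}

The next lemma singles out $\phi$ among the possible profiles.

\begin{lemma}\label{Lem:Axis}
We have $(y_*-y)^2\,b(y)\to1$ as $y\to y_*^-$.
\end{lemma}

\begin{proof}
In this proof $J$ and $E$ are evaluated at $s=0$, and $0<y<y_*$. The function $q:=J/b^2$ takes values in $[0,1]$, and it is nonincreasing by \eqref{Eq:Wronsk}. Let $q_*$ be its limit at $y_*$. By \eqref{Eq:b}, $b''=(6+\nu q_*+o(1))b^2$. Since $b\to\infty$, it follows that $(b')^2=\frac23(6+\nu q_*+o(1))b^3$, and hence
\[
b=(\kappa+o(1))(y_*-y)^{-2},\qquad\kappa:=\frac6{6+\nu q_*}\leq1 .
\]
From $E_y=2\nu qb^2b'$ we get $E=(\frac{2\nu}3q_*+o(1))b^3$. So \eqref{Eq:Jup} yields
\[
J_{yy}\leq(12+2\nu)bJ+2E=\Big(\big(12+\tfrac{10}3\nu\big)q_*\kappa^3+o(1)\Big)(y_*-y)^{-6}.
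\]
We integrate twice and compare with $J=(q_*\kappa^2+o(1))(y_*-y)^{-4}$. This gives
\[
20\,q_*\leq\big(12+\tfrac{10}3\nu\big)\kappa\,q_*\leq17.4\,q_* .
\]
Thus $q_*=0$ and $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Constant}]
Let $T_*:=y_*/\sqrt\beta$. If $0\leq t<T_*$ and $r\leq3(T_*-t)$, then $|s|\,b(y)\leq27\e<1$ by \eqref{Eq:TypeI}. So \eqref{Def:U} defines a smooth solution on this region, with data $(\gamma_0,\gamma_1)$.

For $0<\la\leq y_*$ we consider
\[
U^\la(\eta,\xi):=\la^2U(y_*+\la\eta,\la^2\xi)\quad\text{on}\quad\Omega:=\big\{(\eta,\xi)\in\C^2:|\eta+1|<\tfrac12,\ |\xi|<\tfrac1{24}\big\}.
\]
On $\Omega$ we have $|y_*+\la\eta|\leq y_*-\la/2$. By \eqref{Eq:TypeI} and \eqref{Eq:Majorant}, the functions $U^\la$ are holomorphic solutions of \eqref{Eq:U} on $\Omega$ with $|U^\la|\leq24$. By Montel's theorem, every sequence $\la\to0$ has a subsequence along which $U^\la$ converges locally uniformly to a holomorphic solution $U^0$. Lemma \ref{Lem:Axis} gives $U^0(\eta,0)=\eta^{-2}$ for real $\eta$, and hence for all $\eta$.

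A holomorphic solution of \eqref{Eq:U} on $\Omega$ is determined by its values at $\xi=0$. Indeed, the equation expresses $(n+1)(\nu+4\e n)$ times the coefficient of $\xi^{n+1}$ through the coefficients of lower powers of $\xi$. As $(\eta^2-\xi)^{-1}$ is such a solution, we conclude that
\[
U^\la\to(\eta^2-\xi)^{-1}\quad\text{as}\quad\la\to0,
\]
locally uniformly on $\Omega$ together with all derivatives. With $\la=\sqrt\beta\,\tau$, the left side of \eqref{Eq:ConvConst} equals
\[
\alpha\e\,\big(U^\la(-1,-\e\rho^2),\ \partial_\eta U^\la(-1,-\e\rho^2)\big).
\]
Since $4\e<\frac1{24}$, this proves \eqref{Eq:ConvConst}.
\end{proof}

\section{Data of large amplitude}\label{Sec:Large}
\noindent We use the stability of $A_T$ in the following form. It is \cite[Theorem 1.2]{DonOst24} with, in the notation of that paper, the height function $h\equiv-1$ and the parameters $r=2$, $R=3$, $\kappa=-\frac13$. Below, $A_1$ stands for the connection $A_T$ with $T=1$.

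\begin{theorem}[Donninger and Ostermann]\label{Thm:Stability}
Let $d\geq5$, and let $k\geq\frac{d+1}2$ be an integer. There exist $\delta_*,\omega>0$ and $N\geq1$ such that the following holds for $0<\delta\leq\delta_*$. Let $(\varphi_0,\varphi_1)$ be smooth equivariant 1-forms supported in $\B^d_2$ with $\|(\varphi_0,\varphi_1)\|_{H^k\times H^{k-1}(\R^d)}\leq\delta/N$. Then there is $T\in[1-\delta,1+\delta]$ such that the data $(A_1,\partial_tA_1)|_{t=0}+(\varphi_0,\varphi_1)$ launch a smooth equivariant solution $A$ of \eqref{Eq:YM} on $\{0\leq t<T-|x|/3\}$, and
\[
\big\|(T-t)A\big(t,(T-t)\,\cdot\,\big)-\Phi\big\|_{H^k(\B^d_3)}\lesssim(T-t)^\omega\quad\text{for}\quad0\leq t<T .
\]
\end{theorem}

Together with Proposition \ref{Prop:Constant}, this shows that the nonzero nonnegative constants lie in the interior of the basin of attraction of the family $A_T$.

\begin{theorem}\label{Thm:Neighborhood}
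Let $d\geq1000$, let $k>\frac d2+1$ be an integer, and let $\omega$ be as in Theorem \ref{Thm:Stability}. Let $(\gamma_0,\gamma_1)$ and $T_*$ be as in Proposition \ref{Prop:Constant}, and let $\theta>0$. Then there is a neighborhood $\mathcal U$ of $(\gamma_0,\gamma_1)$ in $C^\infty(\overline{\B^{d+2}_{2T_*}})^2$ with the following property. Every solution of \eqref{Eq:u} with smooth data whose restriction lies in $\mathcal U$ blows up at the origin at a time $T$ with $|T-T_*|<\theta$, and satisfies \eqref{Eq:MainEst}.
\end{theorem}

\begin{proof}
Let $\delta:=\min\{\delta_*,\frac12\}$. Fix a smooth radial cutoff $\chi$ supported in $\B^d_2$ and equal to $1$ on $\B^d_{3/2}$. For $t_1<T_*$, $\tau:=T_*-t_1$ and a solution $u$, we define
\[
\varphi[u]:=\chi\cdot\Big(\big(\tau^2u(t_1,\tau|\cdot|)\,\sigma,\ \tau^3u_t(t_1,\tau|\cdot|)\,\sigma\big)-(A_1,\partial_tA_1)|_{t=0}\Big).
\]
Let $u^*$ be the solution from Proposition \ref{Prop:Constant}. By \eqref{Eq:ConvConst} we can fix $t_1\in(0,T_*)$ such that $\tau<\theta$ and $\|\varphi[u^*]\|_{H^k\times H^{k-1}}<\delta/N$.

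The solution $u^*$ is smooth on the compact truncated lightcone
\[
K:=\{(t,r):0\leq t\leq t_1,\ r\leq2\tau+t_1-t\}\subseteq\{r\leq2(T_*-t)\}.
\]
Eq.~\eqref{Eq:u} is a semilinear wave equation on $\R^{1+(d+2)}$ with a polynomial nonlinearity. By standard energy estimates, data near $(\gamma_0,\gamma_1)$ in $C^\infty(\overline{\B^{d+2}_{2T_*}})^2$ give rise to smooth solutions on $K$, which depend continuously on the data in $C^\infty(K)$. We can therefore choose $\mathcal U$ so that for data in $\mathcal U$ the solution $u$ exists on $K$ and $\|\varphi[u]\|_{H^k\times H^{k-1}}<\delta/N$.

We apply Theorem \ref{Thm:Stability} to the perturbation $\varphi[u]$, and obtain a solution with blowup time $T'\in[\frac12,\frac32]$. On the base of $\Gamma_{T'}$ its data agree with those of $\tau^2u(t_1+\tau t,\tau r)$. By finite speed of propagation and \eqref{Eq:Scaling}, $u$ extends smoothly to $\Gamma_T$, where $T:=t_1+\tau T'$, and it satisfies \eqref{Eq:MainEst}. Clearly $|T-T_*|\leq\tau/2<\theta$.

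Since $k>\frac d2+1$, the convergence in \eqref{Eq:MainEst} also holds in $C^1$. Hence $(T-t)^2u(t,0)\to\alpha/\beta$, and $T$ is the blowup time at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Let $T_0$ and $T_1$ be the times $T_*$ from Proposition \ref{Prop:Constant} for the data $(1,0)$ and $(0,1)$, respectively.

In case (a) we apply the scaling \eqref{Eq:Scaling} with $\la:=(af(0))^{-1/2}$. The data become
\[
\Big(\frac{f(\la\,\cdot)}{f(0)},\ \la\,\frac{g(\la\,\cdot)}{f(0)}\Big),
\]
and as $a\to\infty$ they converge to $(1,0)$ in $C^\infty$ on every closed ball. In case (b) we take $\la:=(ag(0))^{-1/3}$. The data become
\[
\Big(\la^2f(\la\,\cdot),\ \frac{g(\la\,\cdot)}{g(0)}\Big),
\]
and they converge to $(0,1)$ in the same sense.

In either case, for any given $\theta>0$, Theorem \ref{Thm:Neighborhood} applies to the rescaled solution once $a$ is large enough. Its blowup time is $T(a)/\la$, which proves (1). The estimate \eqref{Eq:MainEst} is preserved by the scaling, up to the value of the implicit constant, and this proves (2).
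\end{proof}

\end{document}
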